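\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\title{Spectral crystallization beyond close packing\\ in dimensions $2$, $8$ and $24$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We minimize the mean first Dirichlet eigenvalue of disjoint cells that have a prescribed number density and fill at most a fraction $\rho$ of $\R^d$. Up to the sphere packing density, balls are optimal. At $\rho=1$ and $d=2$ the problem is the honeycomb conjecture of Caffarelli and Lin. For $d=2,8,24$ we find the exact minimizer for every $\rho$ in an interval above the packing density. It consists of translates of one cell by the hexagonal lattice, the $E_8$ lattice or the Leech lattice, and it is unique among periodic configurations. The cell is not a ball, and it meets each of its $6$, $240$ or $196560$ neighbors along a piece of hypersurface. The competing cells are arbitrary bounded open sets and may have different volumes. We deduce the sharp asymptotics for many cells in a bounded container, for both the mean and the largest eigenvalue. The interval is not explicit, and the case $\rho=1$ remains open.
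\end{abstract}

\section{Introduction}

Caffarelli and Lin conjectured that a planar domain is best divided into many cells of small first Dirichlet eigenvalue by the regular hexagonal tiling \cite{CL}; see also \cite{HHOT}. The polygonal Faber--Krahn inequality, recently proved by Wang \cite{Wang} and by Li \cite{Li}, leads to the hexagonal bound for convex polygonal cells \cite{BFVV,Li}. Without convexity a cell can lower its eigenvalue by bulging into a neighbor, and no inequality for a single polygon applies. We prove an exact crystallization theorem for unrestricted cells when they are allowed to fill only part of the space.

A \emph{periodic packing} of $\R^d$ consists of a lattice $\Gamma$ and nonempty bounded open sets $\Omega_1,\dots,\Omega_k$ all of whose $\Gamma$-translates are pairwise disjoint. Let $v=|\R^d/\Gamma|/k$ be the volume per cell. The \emph{filling fraction} and the \emph{energy} of the packing are
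\[
 \frac1{kv}\sum_{i=1}^k|\Omega_i|
 \qquad\text{and}\qquad
 \frac{v^{2/d}}k\sum_{i=1}^k\lambda_1(\Omega_i).
\]
Both are invariant under dilation. Let $\Delta_d$ be the sphere packing density. If the filling fraction is limited to $\rho<\Delta_d$, the Faber--Krahn inequality shows that equal balls are optimal, and their positions are not determined. If $\rho>\Delta_d$, equal balls no longer fit. The cells must deform, and their shapes and positions have to be found together.

For $d=2,8,24$ let $\Lambda$ be the hexagonal lattice, the $E_8$ lattice and the Leech lattice, respectively.

\begin{theorem}\label{thm:main}
Let $d\in\{2,8,24\}$. There is $\rho_d>\Delta_d$ such that the following holds for $\Delta_d<\rho<\rho_d$. Among periodic packings of filling fraction at most $\rho$, the least energy $\mathcal E_d(\rho)$ is attained by the $\Lambda$-translates of a single domain $\Omega$. This minimizer is unique up to similarities and null sets.

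The domain $\Omega$ is of class $C^{1,1/4}$ and has all the symmetries of $\Lambda$. It shares a subset of its boundary of positive $(d-1)$-dimensional measure with each nearest translate. For $d=2$ and $d=8$ it lies in the Voronoi cell of $\Lambda$.
\end{theorem}

In the plane, $\Omega$ is a hexagon with rounded corners. The same constant governs the problem in a container.

\begin{corollary}\label{cor:container}
Let $d$ and $\rho$ be as in Theorem~\ref{thm:main}, and let $U\subset\R^d$ be a nonempty bounded open set with $|\partial U|=0$. Then
\[
 \lim_{k\to\infty}\Bigl(\frac{|U|}k\Bigr)^{2/d}\inf\frac1k\sum_{i=1}^k\lambda_1(\Omega_i)
 =\lim_{k\to\infty}\Bigl(\frac{|U|}k\Bigr)^{2/d}\inf\max_{i\le k}\lambda_1(\Omega_i)=\mathcal E_d(\rho),
\]
where the infima are over disjoint open sets $\Omega_1,\dots,\Omega_k\subset U$ with $\sum_i|\Omega_i|\le\rho|U|$.
\end{corollary}

The result is also quantitative. Theorem~\ref{thm:tangent} bounds the number of defects and the total squared strain by the excess energy, with constants independent of the number of cells.

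The Caffarelli--Lin conjecture is the case $d=2$, $\rho=1$. We do not prove it. Our argument needs $\rho$ close to $\Delta_d$ and gives no value for $\rho_d$. In that range, however, the comparison is exact: there is no error term in $\rho-\Delta_d$.

\paragraph{The three ingredients.}
We replace the volume constraint by a penalty and work with $J(\Omega)=\lambda_1(\Omega)+\alpha|\Omega|$.

\emph{A contact pressure.} When the lattice is slightly too small for the optimal ball, the cell is pressed against its neighbors. Proposition~\ref{prop:cell} constructs this cell by solving a variational inequality. The multiplier is a H\"older continuous pressure on each contact. Its integral $f$ is the contact force.

\emph{An inequality for one cell.} In an arbitrary packing we place a copy of this pressure on the segment joining the centers of any two nearby cells, and charge each cell for the volume it occupies there. Disjointness bounds the two charges by a multiple of the distance between the centers, whatever the shape of the interface. This decouples the cells. Proposition~\ref{prop:one-cell} shows that the lattice cell minimizes the charged energy, and that displacing its contacts gains at most $o(f)$ times the square of the displacement.

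\emph{Rigidity of the densest packing.} What remains is a pair energy of the centers, multiplied by $f$. Proposition~\ref{prop:points} bounds it below by its lattice value plus a fixed multiple of the squared strain. This term is of order $f$, so it absorbs the errors of order $o(f)$.

\subsection{Relation to earlier work}
Wang's proof of the polygonal inequality \cite{Wang} adds up estimates on small cells by means of a supporting line at the regular configuration. Theorem~\ref{thm:tangent} is a supporting-line inequality of the same kind for packings. The reduction of the convex honeycomb problem to polygonal inequalities is due to Bucur, Fragal\`a, Velichkov and Verzini \cite{BFVV}. Honeycomb theorems without convexity are known for the perimeter \cite{Hales} and for the Cheeger constant \cite{BF}. For Dirichlet eigenvalues of general cells, Bourgain \cite{Bourgain} and Steinerberger \cite{Steinerberger} improved the Faber--Krahn lower bound, without reaching a sharp constant.

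The functional $\sum_i(\lambda_1(\Omega_i)+\alpha|\Omega_i|)$ was studied by Bucur and Velichkov \cite{BuV}. Bogosel and Velichkov related it to circle packing for large $\alpha$ and computed periodic minimizers \cite{BoV}. De Philippis, Spolaor and Velichkov proved regularity of its minimizers \cite{DSV}. We know of no earlier determination of the minimizer for many cells once the balls cease to fit.

Several of our tools are borrowed. The passage from arbitrary sets to regular ones is the selection principle of Cicalese and Leonardi \cite{CiL}, as used for $\lambda_1$ in \cite{BDV}. The coordinates of Section~\ref{sec:chart} are a partial hodograph transform \cite{KN}. The separate treatment of defects and elastic strain follows Theil \cite{Theil}. In dimensions $8$ and $24$ we use the method of Cohn and Elkies, including their uniqueness argument \cite{CE}, with the functions found by Viazovska \cite{Viazovska} and by Cohn, Kumar, Miller, Radchenko and Viazovska \cite{CKMRV}.

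\section{Cells close to a ball}\label{sec:chart}

Scale $\Lambda$ to have minimal distance $2$. Write $v_\Lambda$ for its covolume, $\cN=\{\nu:|\nu|=1,\ 2\nu\in\Lambda\}$ and $\kappa=\#\cN$. Let $G$ be the group of orthogonal maps preserving $\cN$. We use the following facts \cite{CS}. The set $2\cN$ generates $\Lambda$, and $\kappa$ is the kissing number of $\R^d$. The group $G$ contains $-I$ and is transitive on $\cN$. The stabilizer $G_\nu$ acts on $\nu^\perp$ by a nontrivial irreducible representation; it is a group of order two, $W(E_7)$ or $Co_2$.

Let $B$ be the unit ball and $\lambda_B=\lambda_1(B)$. Let $\varphi$ be its positive eigenfunction with $\int\varphi^2=1$, extended by zero. Put $\alpha=2\lambda_B/(d|B|)$, which is the value of $|\nabla\varphi|^2$ on $\partial B$. Below, $u$ always denotes a nonzero nonnegative function in $H^1(\R^d)$ with bounded support. Set
\[
 J(u)=\frac{\int|\nabla u|^2}{\int u^2}+\alpha|\{u>0\}|,\qquad
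 J(\Omega)=\lambda_1(\Omega)+\alpha|\Omega|,\qquad J_0=J(\varphi).
\]
By the Faber--Krahn inequality and the choice of $\alpha$, we have $J\ge J_0$.

\subsection{Centers}
Fix a nonzero smooth radial function $\zeta\ge0$ supported in $B_{1/4}$. For a small fixed $\eps_1>0$ let $\cC$ be the class of $u$ satisfying
\begin{equation}\label{eq:centered}
 \int u\zeta=\int\varphi\zeta,\qquad\int u\zeta\,x\,dx=0,
\end{equation}
and $\|u-\varphi\|_{L^2}\le\eps_1$. This class is invariant under $O(d)$.

\begin{lemma}\label{lem:center}
Suppose $J(u_n)\to J_0$. After translation and multiplication by constants, $u_n\in\cC$ for large $n$, $u_n\to\varphi$ in $H^1$, and $|\{u_n>0\}\triangle B|\to0$. If the $u_n$ already belong to $\cC$, these limits hold without any normalization.
\end{lemma}
\begin{proof}
The stability theorem of \cite{BDV} bounds the squared Fraenkel asymmetry of a set by a constant times its Faber--Krahn deficit. Hence $|\{u_n>0\}\triangle B|\to0$ after translation. Normalize $\int u_n^2=1$. By the Sobolev inequality the mass outside $B$ tends to zero. Every weak limit therefore lies in $H_0^1(B)$, has mass one, and has energy at most $\lambda_B$. Thus $u_n\to\varphi$ in $H^1$.

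The map $(a,x_0)\mapsto\int au(x+x_0)\zeta(x)\,(1,x)\,dx$ depends continuously in $C^1$ on $u\in L^2$. For $u=\varphi$ its differential at $(1,0)$ is invertible. The inverse function theorem gives normalizations satisfying \eqref{eq:centered}. It also shows that $\varphi$ is the only function $a\varphi(\cdot+x_0)$ in $\cC$ when $\eps_1$ is small, which gives the last assertion.
\end{proof}

\subsection{Convexity in fixed coordinates}
Fix a smooth $G$-equivariant vector field $Y$ on $\overline B$ with $Y\cdot x\ge0$, with $Y\cdot x>0$ on $\partial B$, with $Y=0$ on $B_{1/2}$, and with $Y=\nu$ near each $\nu\in\cN$. Then $\omega=\varphi-Y\cdot\nabla\varphi$ is positive on $\overline B$. For small $w\in C^1(\overline B)$ define $u_w$ by
\[
 u_w\bigl(x+w(x)Y(x)\bigr)=\varphi(x)\bigl(1+w(x)\bigr)\qquad(x\in\overline B),
\]
and by zero elsewhere. The function $u_w$ satisfies \eqref{eq:centered} exactly when $w$ belongs to
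\[
 H=\Bigl\{w\in H^1(B):\int w\varphi\zeta=0,\ \int w\varphi\zeta\,x\,dx=0\Bigr\}.
\]
We write $\|\cdot\|$ for the norm of $H^1(B)$.

Fix a small $r_0>0$. For $y\in\nu^\perp$ with $|y|\le r_0$ put
\[
 b_\nu(y)=y+\sqrt{1-|y|^2}\,\nu,\qquad h_\nu(y)=\sqrt{1-|y|^2}+w(b_\nu(y)).
\]
Near $\nu$ the set $\{u_w>0\}$ is $\{y+s\nu:s<h_\nu(y)\}$. The height $h_\nu$ is an affine function of $w$.

Say that $u_n\to\varphi$ \emph{regularly} if the convergence is uniform and the following holds for some $\beta>0$. The sets $\{u_n>0\}$ are enclosed by graphs over $\partial B$ that converge to $\partial B$ and are bounded in $C^{1,\beta}$, and the $u_n$ are bounded in $C^{1,\beta}$ on the closures of these sets. In that case $u_n=u_{w_n}$ for large $n$, with $w_n\to0$ in $C^1(\overline B)$. To see this, extend $u_n$ across its free boundary with a uniform $C^{1,\beta}$ bound and solve the defining equation for $w(x)$. The implicit function theorem applies because the $w$-derivative of the equation tends to $-\omega$.

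We also need to move the points of $\cN$ independently. Choose cutoffs $\chi_\nu$, equal to one near $\nu$, with disjoint supports outside $B_{1/2}$. For a family $A=(A_\nu)_{\nu\in\cN}$ of small skew matrices put $\Psi_A(x)=\exp(\sum_\nu\chi_\nu(x)A_\nu)\,x$. This diffeomorphism preserves $|x|$, is the identity on $B_{1/2}$, and equals $e^{A_\nu}$ near $\nu$. Set
\[
 \cJ(A,w)=J(u_w\circ\Psi_A^{-1}),\qquad\cJ(w)=\cJ(0,w).
\]
Primes denote derivatives in $w$. After a change of variables, the energy, the mass and the volume are integrals over $B$ of smooth functions of $(x,A,w,\nabla w)$. Hence $\cJ$ is smooth for small $A$ and small $w\in C^1$. The forms $\partial_A^j\cJ''(A,w)$ are bounded on $H^1$ and depend continuously on $(A,w)$ in the $C^1$ topology. Since $\varphi\circ\Psi_A^{-1}=\varphi$ minimizes $J$,
\begin{equation}\label{eq:flat}
 \cJ(A,0)=J_0,\qquad\cJ'(A,0)=0\qquad\text{for every }A.
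\end{equation}

\begin{lemma}\label{lem:convex}
The form $\cB=\cJ''(0)$ is coercive on $H$. There is $c>0$ such that, for small $A$ and for $w,w+\xi\in H$ small in $C^1$,
\begin{equation}\label{eq:convex}
 \cJ(A,w+\xi)\ge\cJ(A,w)+\cJ'(A,w)\xi+c\|\xi\|^2 .
\end{equation}
\end{lemma}
\begin{proof}
The derivative of $u_{sw}$ at $s=0$ is $z=\omega w$. If $z\perp\varphi$ in $L^2$, the mass is constant to first order. Then $\frac12\cB(w,w)$ is the usual second variation of the one-phase functional $\int(|\nabla u|^2-\lambda_Bu^2)+\alpha|\{u>0\}|$, namely
\[
 Q(z)=\int_B(|\nabla z|^2-\lambda_Bz^2)+(d-1)\int_{\partial B}z^2 .
\]
As $J$ is unchanged when $u$ is multiplied by a constant, in general $\cB(w,w)=2Q(z-\langle z,\varphi\rangle\varphi)$.

Decompose into spherical harmonics. In degree one the functions $\partial_i\varphi$ solve the Euler equation of $Q$, including its boundary condition, and have a radial factor of one sign. So $Q\ge0$ in degree one, with these functions as its kernel, and $Q>0$ in higher degrees. A radial $z\perp\varphi$ can be written $az_0+z_1$, where $z_0=\frac d2\varphi+x\cdot\nabla\varphi$ and $z_1\in H_0^1(B)$ is orthogonal to $\varphi$. From $-\Delta z_0-\lambda_Bz_0=2\lambda_B\varphi$ we get
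\[
 Q(z)=(d+2)\lambda_Ba^2+Q(z_1),
\]
which is positive unless $z=0$. Thus $\cB\ge0$, and its kernel corresponds to the span of $\varphi,\partial_1\varphi,\dots,\partial_d\varphi$. On the support of $\zeta$ we have $z=\varphi w$, so the kernel meets $H$ only at zero. Since $Q$ differs from the Dirichlet integral by a compact form, $\cB$ is coercive on $H$. Continuity of $\cJ''$ gives \eqref{eq:convex}.
\end{proof}

\section{The lattice cell and its contact pressure}\label{sec:cell}

Let $t=1-\delta$ with $\delta>0$ small. From now on $o(1)$ denotes a quantity tending to zero as $t\uparrow1$, uniformly in all other data. For $w$ small in $C^1$, the $t\Lambda$-translates of $\{u_w>0\}$ are disjoint provided that $w$ lies in the convex set
\[
 \cK_t=\{w\in H:\ h_\nu(y)+h_{-\nu}(y)\le2t\ \text{ for }\nu\in\cN,\ |y|<r_0\}.
\]
Indeed, only nearest translates can meet, and only near the points of $\cN$. If $\chi$ is a fixed cutoff equal to one near $\partial B$ and to zero on $B_{1/2}$, then $\cK_t=\cK_1-\delta\chi$ and $0\in\cK_1$.

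We use the following estimate for the thin obstacle problem \cite{RS}. Suppose $z$ minimizes a Dirichlet integral with smooth positive definite coefficients on a half-ball, under the constraint $z\le\psi$ on the flat part of the boundary. Then, for $0<\beta<1/2$,
\begin{equation}\label{eq:thin}
 \|z\|_{C^{1,\beta}(\overline{B_{1/2}^+})}\le C\bigl(\|z\|_{H^1(B_1^+)}+\|\psi\|_{C^{1,\beta}}\bigr).
\end{equation}

\begin{lemma}\label{lem:linear}
Let $\cR\xi=\int_B(a\cdot\nabla\xi+a_0\xi)$, and let $w$ minimize $\frac12\cB(w,w)+\cR w$ on $\cK_t$. If $\eps=\delta+\|(a,a_0)\|_{L^\infty}$ is small, then
\[
 \|w\|\le C\bigl(\delta+\|(a,a_0)\|_{L^2}\bigr),\qquad
 \|w\|_{C^{1,1/4}}\le C\bigl(\|(a,a_0)\|_{C^{0,1/4}}+\eps^{3/8}\bigr).
\]
\end{lemma}
\begin{proof}
Coercivity and comparison with $-\delta\chi$ give the first bound. Put $z=\omega w$. The conditions defining $H$ and the projection in the formula for $\cB$ contribute only smooth sources of size $O(\eps)$. Away from the patches $b_\nu(\{|y|\le r_0\})$, the function $z$ therefore solves the Robin problem of $Q$ with divergence-form data, and the Schauder estimates apply.

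Let $\sigma$ be the reflection in $\nu^\perp$. It preserves $Q$ and exchanges the patches at $\nu$ and $-\nu$, and $\omega\circ\sigma=\omega$ on them. The constraint reads
\[
 z+z\circ\sigma\le\omega b,\qquad b=2t-2\sqrt{1-|y|^2}\ge|y|^2-2\delta .
\]
Near the patch the odd part $z-z\circ\sigma$ is unconstrained, so the Schauder estimates apply to it as well. The even part $z^+=z+z\circ\sigma$ solves a scalar thin obstacle problem. It is a subsolution of the Robin problem, so the local maximum principle gives $z^+\le C_1\eps\,\omega$.

Take $\gamma=(C_1+2)\eps$ and a smooth function $T$ with $T(s)=s$ for $s\le1$, with $1\le T(s)\le s$ for $s\ge1$, and constant for $s\ge3$. Then $z^+$ also solves the problem with obstacle $\omega\gamma T(b/\gamma)$. This obstacle extends smoothly past the edge of the patch, and its $C^{1,1/4}$ norm is $O(\eps^{3/8})$. Locally, subtract a solution of the unconstrained Robin problem with the same data, divide by a positive solution of the homogeneous problem, and flatten the sphere. The second bound then follows from \eqref{eq:thin}.
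\end{proof}

\begin{proposition}[The lattice cell]\label{prop:cell}
For $t<1$ close to one there is a $G$-invariant $w_t\in\cK_t$, bounded in $C^{1,1/4}$ and continuous in $t$ with values in $H^1$, such that $\|w_t\|_{C^1}=o(1)$. The function $u_t=u_{w_t}$ is a first eigenfunction of $\Omega_t=\{u_t>0\}$. There are functions $p_\nu\ge0$ on $\nu^\perp$ with the following properties.
\begin{enumerate}
\item[(i)] They are bounded in $C^{0,1/4}$ and supported in $|y|\le o(1)$, and $\sup p_\nu=o(1)$.
\item[(ii)] $p_{-\nu}=p_\nu$, and $p_{g\nu}(gy)=p_\nu(y)$ for $g\in G$.
\item[(iii)] $\cJ'(w_t)\xi=-\sum_\nu\int p_\nu(y)\,\xi(b_\nu(y))\,dy$ for every $\xi\in H^1(B)$.
\item[(iv)] The number $f=\int p_\nu$ is positive, and the heights of $\Omega_t$ satisfy $\int p_\nu h_\nu=tf$.
\item[(v)] With $e=J(\Omega_t)$, one has $0\le e-J_0=o(1)f$ and $\|w_t\|^2=o(1)f$.
\end{enumerate}
\end{proposition}
\begin{proof}
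\emph{Step 1: a fixed point.} Write $\cJ'(w)=\cB(w,\cdot)+\cR(w)$. By Taylor's formula $\cR(w)$ has the form used in Lemma~\ref{lem:linear}. If $\|w\|_{C^{1,1/4}}\le\tau$ is small, its coefficients are $O(\tau^2)$ in $C^{0,1/4}$ and $O(\|w\|_{C^1}^2)$ in $L^\infty$. They are Lipschitz from $H^1$ to $L^2$ with constant $O(\tau)$.

Consider the $H^1$-closed set
\[
 \{w\in\cK_t:\ \|w\|_{C^{1,1/4}}\le\tau,\ \|w\|\le C_0\delta\}.
\]
On this set $\|w\|_{C^1}=o(1)$ by interpolation. Send $w$ to the minimizer in Lemma~\ref{lem:linear} with $\cR=\cR(w)$. Choose $C_0$ large, then $\tau$ small, and finally $\delta$ small. The lemma shows that the set is mapped into itself, and coercivity of $\cB$ shows that the map is a contraction in $H^1$. Its fixed point $w_t$ satisfies
\begin{equation}\label{eq:VI}
 \cJ'(w_t)(w-w_t)\ge0\qquad(w\in\cK_t).
\end{equation}
Uniqueness makes $w_t$ invariant under $G$. Coercivity and $\cK_t=\cK_1-\delta\chi$ give $\|w_t-w_{t'}\|\le C|t-t'|$.

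\emph{Step 2: the pressure.} Let $\lambda$ be the Rayleigh quotient of $u_t$. Interior variations in \eqref{eq:VI} give
\[
 -\Delta u_t-\lambda u_t=\zeta\,(m_0+m\cdot x)\qquad\text{in }\Omega_t
\]
for some multipliers $m_0,m$. Evenness gives $m=0$, and testing with $u_t$ gives $m_0=0$. Thus $u_t$ is a first eigenfunction.

Put $p=|\nabla u_t|^2/\int u_t^2-\alpha$ on $\partial\Omega_t$. By Hadamard's formula the first variation of $J$ is $-\int_{\partial\Omega_t}p\,V$, where $V$ is the normal velocity. By \eqref{eq:VI}, $p$ vanishes outside the contact set $\{h_\nu+h_{-\nu}=2t\}$. That set lies in $|y|\le o(1)$. Define $p_\nu(y)=p(y+h_\nu(y)\nu)$, extended by zero. On the patch $V\,dS=\xi(b_\nu(y))\,dy$, which proves (iii).

Lowering $h_\nu$ is always admissible, so $p_\nu\ge0$. Changing $h_\nu$ and $h_{-\nu}$ by opposite amounts is also admissible, so $p_\nu=p_{-\nu}$. The rest of (i) and (ii) follows from Step~1.

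\emph{Step 3: the force.} If $f=0$, then $\cJ'(w_t)=0$, and \eqref{eq:convex} forces $w_t=0$. This is impossible because $0\notin\cK_t$. On the support of $p_\nu$ we have $h_\nu+h_{-\nu}=2t$. The symmetry $-I$ gives $\int p_\nu h_\nu=\int p_{-\nu}h_{-\nu}$, and (iv) follows. Finally, apply \eqref{eq:convex} with $w=w_t$ and $\xi=-w_t$:
\[
 J_0\ge e+\sum_\nu\int p_\nu\bigl(h_\nu-\sqrt{1-|y|^2}\bigr)+c\|w_t\|^2\ge e-\kappa\delta f+c\|w_t\|^2 .
\]
Since $e\ge J_0$, this proves (v).
\end{proof}

\section{An inequality for one cell}\label{sec:one}

For an arbitrary $u$ define
\[
 P_\nu(u)=\int_{\nu^\perp}p_\nu(y)\Bigl(\tfrac12+\bigl|\{s\in(\tfrac12,\tfrac54):u(y+s\nu)>0\}\bigr|\Bigr)\,dy .
\]
If $u=u_w$, then $P_\nu(u)=\int p_\nu h_\nu$. In particular $P_\nu(u_t)=tf$. By Proposition~\ref{prop:cell}(ii), $P_\nu(u\circ g)=P_{g\nu}(u)$ for $g\in G$.

A \emph{load} is a list of at most $\kappa$ triples $(\theta,\nu,R)$ with $0\le\theta\le2$, $\nu\in\cN$ and $R\in O(d)$. The corresponding charged energy is
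\[
 L(u)=J(u)+\sum_{(\theta,\nu,R)}\theta\,\bigl(P_\nu(u\circ R)-tf\bigr).
\]

\begin{proposition}[The charged energy]\label{prop:one-cell}
There is $\eps_2>0$ such that the following holds for $t$ close to one and every $u\in\cC$.
\begin{enumerate}
\item[(a)] For every load, $L(u)\ge e-o(1)f$.
\item[(b)] For the load $(\theta_\nu,\nu,e^{A_\nu})_{\nu\in\cN}$ with $|A|\le\eps_2$,
\[
 L(u)\ge e-o(1)f\sum_\nu\bigl(|A_\nu|^2+(\theta_\nu-1)^2\bigr).
\]
If $A=0$ and every $\theta_\nu=1$, equality holds only for $u=u_t$.
\end{enumerate}
\end{proposition}

We first show that it suffices to consider regular functions. We use the theory of almost minimizers of
\[
 \mathcal A(u,B_r)=\int_{B_r}\bigl(|\nabla u|^2+q\,1_{\{u>0\}}\bigr),
\]
where $q$ is bounded above and below by positive constants. Suppose that $\mathcal A(u,B_r)\le(1+Cr)\mathcal A(v,B_r)$ whenever $v=u$ outside a small ball $B_r$. Then $u$ is locally Lipschitz, and $\sup_{B_r(x)}u\ge cr$ at points $x\in\overline{\{u>0\}}$ for small $r$ \cite{DT}. Suppose also that $q$ is H\"older continuous and that, at a free boundary point and a sufficiently small scale, $u$ is sufficiently close to a half-space solution. Then the free boundary is a $C^{1,\beta}$ graph near that point \cite{DET}. All the constants depend only on the stated data and on an $H^1$ bound for $u$.

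\begin{lemma}\label{lem:regular}
Let $\Pi_n\ge0$ satisfy $\sup\Pi_n\to0$ and be bounded in $C^{0,1/4}$ on $\{3/4<|x|<9/8\}$. Let $r_n\ge2$, and let $u_n$ minimize $J(u)+\int_{\{u>0\}}\Pi_n$ on $\cC\cap H_0^1(B_{r_n})$. Then $u_n\to\varphi$ regularly.
\end{lemma}
\begin{proof}
Comparison with $\varphi$ gives $J(u_n)\to J_0$, so Lemma~\ref{lem:center} applies. Drop the index $n$, and write $\mathcal F$ for the functional.

\emph{Removing the constraints.} Let $0\le v\in H_0^1(B_{r_n})$ be bounded in $H^1$ and close to $u$ in $L^2$. Multiplying $v$ by $1+\zeta(m_0+m\cdot x)$, with $|m_0|+|m|\le C\|u-v\|_{L^1}$, restores \eqref{eq:centered}. This does not change $\{v>0\}$. Therefore
\begin{equation}\label{eq:penal}
 \mathcal F(u)\le\mathcal F(v)+C\|u-v\|_{L^1}.
\end{equation}
Taking $v=(u-s\psi)_+$ with $\psi\ge0$ and letting $s\downarrow0$ gives $-\Delta u\le Cu+C$ in $\R^d$. Hence $u\le C$.

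\emph{Almost minimality.} Put $q=(\alpha+\Pi)\int u^2$, and let $v=u$ outside a small ball $B_r\subset B_2$. We may assume that $0\le v\le\sup u$ and $\mathcal A(v,B_r)\le\mathcal A(u,B_r)$. The masses of $u$ and $v$ differ by at most $C\|u-v\|_{L^1}$, so \eqref{eq:penal} gives
\[
 \mathcal A(u,B_r)\le\mathcal A(v,B_r)+C\|u-v\|_{L^1}.
\]
The difference $u-v$ vanishes outside $\{u>0\}\cup\{v>0\}$. The Cauchy--Schwarz and Poincar\'e inequalities then give $\|u-v\|_{L^1}\le Cr(\mathcal A(u,B_r)+\mathcal A(v,B_r))$. Thus $u$ is an almost minimizer in $B_2$ with uniform constants.

\emph{Convergence.} The Lipschitz bound gives $u_n\to\varphi$ uniformly on $B_{7/4}$. By nondegeneracy, the free boundary in this ball lies in a shrinking neighborhood of $\partial B$. The part of $u$ outside $B_{3/2}$ has a support of small measure, and hence a large Rayleigh quotient if it is nonzero. Deleting it would lower $\mathcal F$ within $\cC$, so it vanishes.

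Since $q\to\alpha=|\nabla\varphi|^2$ on $\partial B$, the flatness condition holds at a fixed small scale at every free boundary point. The free boundaries are therefore graphs over $\partial B$, bounded in $C^{1,\beta}$. Finally, \eqref{eq:penal} gives $|\Delta u|\le C$ in $\{u>0\}$, and the boundary estimates for the Dirichlet problem complete the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:one-cell}]
Up to an additive constant, $L(u)=J(u)+\int_{\{u>0\}}\Pi$. By Proposition~\ref{prop:cell}(i), $\Pi$ satisfies the hypotheses of Lemma~\ref{lem:regular} as $t\uparrow1$, for any choice of loads. For $r\ge2$, the direct method gives a minimizer of $L$ on $\cC\cap H_0^1(B_r)$. Each element of $\cC$ has bounded support, so it suffices to prove the bounds for these minimizers. They converge regularly to $\varphi$.

In particular $\{u>0\}\supset B_{1-o(1)}$, so $P_\nu(u\circ R)\ge(1-o(1))f$. Together with $J(u)\ge J_0\ge e-o(1)f$, this gives (a).

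For (b), write $u\circ\Psi_A=u_w$, where $w\in H$ and $\|w\|_{C^1}=o(1)$. Put $\xi=w-w_t$ and $\ell_\nu(\xi)=\int p_\nu\,\xi\circ b_\nu$. Since $\Psi_A=e^{A_\nu}$ near $\nu$, Proposition~\ref{prop:cell}(iv) gives
\[
 L(u)=\cJ(A,w_t+\xi)+\sum_\nu\theta_\nu\ell_\nu(\xi).
\]
By \eqref{eq:convex} and Proposition~\ref{prop:cell}(iii),
\begin{equation}\label{eq:three}
 L(u)\ge\cJ(A,w_t)+\bigl(\cJ'(A,w_t)-\cJ'(0,w_t)\bigr)\xi+\sum_\nu(\theta_\nu-1)\ell_\nu(\xi)+c\|\xi\|^2 .
\end{equation}
We estimate the first three terms in turn.

\emph{The displaced lattice cell.} By Hadamard's formula, the derivative of $\cJ(A,w_t)$ in $A_\nu$ at $A=0$ is $-\int p\,(A_\nu x)\cdot n\,dS$, taken over the contact at $\nu$. This linear functional on skew matrices is invariant under $G_\nu$. It is therefore represented by a skew matrix commuting with $G_\nu$. Such a matrix preserves $\R\nu$ and $\nu^\perp$. It vanishes on both, because $\nu^\perp$ is irreducible and has odd dimension. So the derivative is zero.

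By \eqref{eq:flat}, the functions $\partial_A^j\cJ(A,\cdot)$ for $j=1,2$ vanish at $w=0$ together with their differentials. Their Hessians are bounded on $H^1$. Hence $|\partial_A^2\cJ(A,w_t)|\le C\|w_t\|^2$, and
\[
 \cJ(A,w_t)\ge e-C|A|^2\|w_t\|^2 .
\]

\emph{The two linear terms.} For the same reason the second term in \eqref{eq:three} is bounded in absolute value by $C|A|\,\|w_t\|\,\|\xi\|$. The trace inequality gives
\[
 |\ell_\nu(\xi)|\le C\|p_\nu\|_{L^2}\|\xi\|\le C(f\sup p_\nu)^{1/2}\|\xi\| .
\]
Completing the square in \eqref{eq:three} yields
\[
 L(u)\ge e+\tfrac c2\|\xi\|^2-C\|w_t\|^2|A|^2-Cf\sup p_\nu\sum_\nu(\theta_\nu-1)^2 .
\]
Now use Proposition~\ref{prop:cell}(i) and (v). If $A=0$, all $\theta_\nu=1$ and $L(u)=e$, then $u$ is itself a minimizer. The last display then gives $\xi=0$.
\end{proof}

\section{Point sets near a densest packing}\label{sec:points}

For a large constant $K$ put
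\[
 \theta(r)=\bigl(1+K(2-r)\bigr)_+,\qquad g(r)=\theta(r)\,(1-r/2).
\]
Thus $g(r)=-\frac12(r-2)+\frac K2(r-2)^2$ for $r\le2+1/K$, and $g=0$ beyond. Define the \emph{strain} at a point $x$ of a discrete set $X$ by
\[
 S(x)=\min_{R\in O(d)}\ \sum_{v\in\Lambda,\ |v|\le4}\min\{1,\dist(x+Rv,X)^2\}.
\]

\begin{proposition}\label{prop:points}
For every sufficiently large $K$ there are $\eta,c>0$ with the following property. If $X$ is $\Gamma$-periodic, has $m$ points per period, and has mutual distances at least $2-\eta$, then
\begin{equation}\label{eq:points}
 \sum_{x\in X/\Gamma}\ \sum_{y\in X\setminus\{x\}}g(|x-y|)+\frac\kappa d\Bigl(\frac{|\R^d/\Gamma|}{v_\Lambda}-m\Bigr)\ge c\sum_{x\in X/\Gamma}S(x).
\end{equation}
\end{proposition}

\begin{proof}[Proof for $d=2$]
Let $S_1(x)$ be defined like $S(x)$, using only the six minimal vectors. Suppose $S_1$ is small at $x$ and at its six neighbors. The hexagon around each neighbor has $x$ as a vertex, and this fixes its orientation. Every lattice vector of length at most $4$ is a sum of at most two minimal vectors. Hence $S(x)\le C\sum_{|y-x|\le3}S_1(y)$ in all cases.

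We may assume $m\ge1$. The Voronoi cells $W_x$ tile the torus, $v_\Lambda=2\sqrt3$ and $\kappa/d=3$. It therefore suffices to prove
\begin{equation}\label{eq:voronoi}
 \sum_{y\ne x}g(|x-y|)+3\bigl(|W_x|/v_\Lambda-1\bigr)\ge cS_1(x).
\end{equation}

Suppose first that $S_1(x)<\eps$, where $\eps$ is small and independent of $K$. Then $W_x$ is cut out by six points at distances $2(1+s_j)$, with successive angles $\pi/3+a_j$, and all other points are farther than $3$ from $x$. When $s=0$, its area is $\sum_j\tan(\pi/6+a_j/2)\ge v_\Lambda+c|a|^2$. The derivative of the area in $s_j$ is a side length, equal to $2/\sqrt3+O(|s|+|a|)$. Therefore
\[
 3\bigl(|W_x|/v_\Lambda-1\bigr)\ge\sum_js_j+c|a|^2-C|s|^2 .
\]
The quantity $g(2+2s_j)+s_j$ equals $2Ks_j^2$ or $s_j$, the latter only when $s_j>0$. It exceeds $(C+1)s_j^2$ if $K$ is large and $\eps$ is small. This gives \eqref{eq:voronoi}.

Suppose now that $S_1(x)\ge\eps$. In a packing of unit disks each Voronoi cell has area at least $2\sqrt3$, with equality only for the regular hexagon \cite{FT}. By compactness, $|W_x|\ge v_\Lambda+c(\eps)$ when $\eta$ is small. Since $g\ge-1/(8K)$ and the sum has boundedly many nonzero terms, \eqref{eq:voronoi} holds for large $K$.
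\end{proof}

\begin{proof}[Proof for $d=8,24$]
By \cite{Viazovska,CKMRV} there is a radial Schwartz function $F$ with
\[
 \widehat F\ge0,\qquad\widehat F(0)=v_\Lambda F(0)>0,\qquad F(r)\le0\quad(r\ge2).
\]
Its zeros in $[2,\infty)$ are exactly the lengths of the nonzero vectors of $\Lambda$. Those larger than $2$ are exactly double, since in that range $F$ is a squared sine times a strictly negative Laplace transform. Poisson summation shows that $\widehat F$ vanishes at the nonzero dual vectors, and so does its gradient. Differentiating Poisson's formula for $s\Lambda$ at $s=1$ gives $2\kappa F'(2)=-dF(0)$. Normalize $F(0)=\kappa/d$, so that $F'(2)=-1/2$.

Put $\psi=g-F$. For large $K$ we have $\psi(r)\ge(r-2)^2$ on $[1,2+1/K]$, and $\psi=-F$ beyond. Thus $\psi\ge0$ on $[1,\infty)$, and it vanishes only at lattice lengths. On $[1,9]$ it is at least a constant times the squared distance to these lengths.

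Let $\mu=\sum_{x\in X}\delta_x-1/v_\Lambda$ and $W=F*\mu=\sum_{y\in X}F(\cdot-y)-F(0)$. Direct expansion shows that the left side of \eqref{eq:points} equals
\[
 \sum_{x\in X/\Gamma}\sum_{y\ne x}\psi(|x-y|)+\int_{\R^d/\Gamma}W\,d\mu .
\]
By Parseval's identity the integral is at least $\|\widehat F\|_\infty^{-1}\int_{\R^d/\Gamma}W^2$. Define
\[
 \Sigma_r(x)=\int_{B_r(x)}W^2+\sum_{y\ne z\in X\cap B_r(x)}\psi(|y-z|).
\]
As $X$ is separated, it suffices to show that $S(x)\le C\Sigma_r(x)$ for some fixed $r$.

\emph{Small strain.} Suppose $S(x)<\eps$ with $\eps$ small. Let $y_v\in X$ be the point near $x+Rv$, for $v\in\Lambda$ with $|v|\le4$. The lattice length nearest to $|y_v-y_{v'}|$ is $|v-v'|$. So the Gram matrix of the vectors $y_v-x$ differs from that of the vectors $v$ by $O(\Sigma_5(x)^{1/2})$. Choose a basis among the $v$, and take the polar decomposition of the linear map sending it to the corresponding $y_v-x$. Its orthogonal factor $R'$ satisfies $y_v-x=R'v+O(\Sigma_5(x)^{1/2})$ for all $v$. Hence $S(x)\le C\Sigma_5(x)$.

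\emph{Large strain.} Since $S$ is bounded, it remains to find $r$ and $c$ such that $S(x)\ge\eps$ implies $\Sigma_r(x)\ge c$. Otherwise a local limit gives a separated set $X\ni0$ with $S(0)\ge\eps$, with $W\equiv0$, and with all its distances among the lattice lengths. Rescale so that $\Lambda$ is unimodular. Then all squared distances in $X$ are even integers, so $X$ generates an even integral lattice $\Lambda'$. Averaging $W=0$ over large balls shows that $X$ has density one. Thus $\Lambda'$ has full rank and is unimodular, and $X$ has full density in $\Lambda'$.

For $d=8$ it follows that $\Lambda'$ is a copy of $E_8$. For $d=24$, a vector $v\in\Lambda'$ with $|v|^2=2$ would make $X$ and $X+v$ disjoint subsets of full density. So $\Lambda'$ has no such vector and is a copy of the Leech lattice \cite{CS}. A point $z\in\Lambda'\setminus X$ would have $W(z)=-F(0)\ne0$. Hence $X=\Lambda'$, contrary to $S(0)\ge\eps$.
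\end{proof}

Fix $K$ and $\eta\le\min\{1/K,1/4\}$ for the rest of the paper. Because $\kappa$ is the kissing number, compactness allows us to assume that each point of $X$ has at most $\kappa$ other points within distance $2+1/K$. We call these its \emph{neighbors}.

\section{Proof of Theorem~\ref{thm:main}}

Consider a periodic packing. Call a cell \emph{round} if $J(\Omega_i)\le J_0+\eps_0$, where $\eps_0$ is a small fixed number. Take a nonnegative first eigenfunction of each round cell. By Lemma~\ref{lem:center} there is a center $c_i$ such that the eigenfunction, translated by $-c_i$ and normalized, belongs to $\cC$. The ball $B_1(c_i)$ lies in $\Omega_i$ up to a set of small measure. For small $\eps_0$, disjointness therefore keeps the centers at mutual distances at least $2-\eta$.

Let $X$ be the periodic set of the points $c_i/t$, and let $m$ be the number of round cells per period. For $x\in X$ write $u^x\in\cC$ for the centered eigenfunction of the corresponding cell.

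\begin{theorem}[A supporting line at the lattice]\label{thm:tangent}
There are $t_0<1$ and $c>0$ such that, for $t_0<t<1$, every periodic packing satisfies
\begin{equation}\label{eq:tangent}
 \sum_{i=1}^k\bigl(J(\Omega_i)-J(\Omega_t)\bigr)\ge\frac{\kappa tf}d\Bigl(k-\frac{|\R^d/\Gamma|}{t^dv_\Lambda}\Bigr)+cf\Bigl(k-m+\sum_{x\in X/t^{-1}\Gamma}S(x)\Bigr).
\end{equation}
If $|\R^d/\Gamma|=kt^dv_\Lambda$ and the left side vanishes, then the packing is $\{\Omega_t+tv:v\in\Lambda\}$ up to a rigid motion and null sets.
\end{theorem}

\begin{proof}
Sums over $x$ run over one period, and all choices are made periodically.

\emph{Step 1: the charge on a pair.} Let $x,y$ be neighbors and $r=|x-y|$. Choose $\nu\in\cN$ and $R\in O(d)$ with $R\nu=(y-x)/r$; the choice is specified in Step~2. Give $x$ the triple $(\theta(r),\nu,R)$ and give $y$ the triple $(\theta(r),-\nu,R)$.

Consider the lines $s\mapsto tx+R(z+s\nu)$ with $z\in\nu^\perp$. On each of them, $P_\nu(u^x\circ R)$ measures the first cell in $\frac12<s<\frac54$, and $P_{-\nu}(u^y\circ R)$ measures the second cell in $tr-\frac54<s<tr-\frac12$. Both intervals lie in $(\frac12,tr-\frac12)$, because $tr\ge7/4$. The cells are disjoint and $p_\nu=p_{-\nu}$, so
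\[
 P_\nu(u^x\circ R)+P_{-\nu}(u^y\circ R)\le f\,tr .
\]
The triples given to $x$ form a load. Let $L_x$ be the charged energy of $u^x$ for this load. Summing over all pairs gives
\begin{equation}\label{eq:decouple}
 \sum_xJ(u^x)\ge\sum_xL_x+tf\sum_x\sum_{y\ne x}g(|x-y|).
\end{equation}

\emph{Step 2: the choice of frames.} Call $x$ \emph{ordered} if $S(x)<\eps_3$, where $\eps_3$ is a small fixed number. Let $R_x$ attain the minimum defining $S(x)$. An ordered point has exactly $\kappa$ neighbors, one near each $x+2R_x\nu$.

If neither member of a pair is ordered, choose $\nu$ and $R$ arbitrarily. Otherwise select an ordered member $x$. Take the $\nu$ for which $y$ is near $x+2R_x\nu$, and take $R$ with $|R-R_x|\le CS(x)^{1/2}$.

Suppose that $y$ is ordered too. The vectors $2\nu+2\nu'$ with $\nu'\in\cN$ have length at most $4$. The points of $X$ near $x+R_x(2\nu+2\nu')$ are therefore the neighbors of $y$. It follows that $R_y^{-1}R$ maps every element of $\cN$ to within $C(S(x)+S(y))^{1/2}$ of an element of $\cN$. The resulting permutation preserves inner products, since these take finitely many values. It is thus given by some $\gamma\in G$, and
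\[
 R_y^{-1}R=e^{A}\gamma,\qquad|A|^2\le C\bigl(S(x)+S(y)\bigr).
\]
Consequently $P_{-\nu}(u^y\circ R)=P_{-\gamma\nu}(u^y\circ R_y\circ e^A)$, and $x$ is the neighbor of $y$ near $y-2R_y\gamma\nu$.

For every ordered $x$, then, $L_x$ is the charged energy of $u^x\circ R_x$ for a load of the form in Proposition~\ref{prop:one-cell}(b). Here $|A|\le C\eps_3^{1/2}\le\eps_2$ and $(\theta_\nu-1)^2\le CS(x)$. For the other points use part~(a) and $S(x)\ge\eps_3$. In both cases
\begin{equation}\label{eq:Lx}
 L_x\ge e-o(1)f\sum_{y\in X,\ |y-x|\le3}S(y).
\end{equation}

\emph{Step 3: summation.} Insert \eqref{eq:Lx} and Proposition~\ref{prop:points} in \eqref{eq:decouple}. The period lattice of $X$ is $t^{-1}\Gamma$, so
\[
 \sum_x\bigl(J(u^x)-e\bigr)\ge\frac{\kappa tf}d\Bigl(m-\frac{|\R^d/\Gamma|}{t^dv_\Lambda}\Bigr)+\bigl(ct-o(1)\bigr)f\sum_xS(x).
\]
Each round cell has $J(\Omega_i)\ge J(u^x)$. Each other cell has $J(\Omega_i)-e\ge\eps_0/2\ge(\kappa/d+1)f$ for $t$ close to one, because $f=o(1)$ and $e-J_0=o(1)$. This proves \eqref{eq:tangent}.

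\emph{Equality.} Under the stated hypotheses $m=k$ and $S\equiv0$. By Step~2, neighboring frames then differ by elements of $G$, so $X$ contains a congruent copy of $\Lambda$. The densities agree, so $X$ is that copy. Every load has $A=0$ and $\theta=1$, and \eqref{eq:decouple} and \eqref{eq:Lx} force $L_x=e$ and $J(\Omega_i)=J(u^x)$. Proposition~\ref{prop:one-cell}(b) gives $u^x\circ R_x=u_t$ for every $x$, and each cell agrees with the positivity set of its eigenfunction up to a null set.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The $t\Lambda$-translates of $\Omega_t$ have filling fraction $\rho(t)=|\Omega_t|/(t^dv_\Lambda)$. This is continuous in $t$ and tends to $|B|/v_\Lambda=\Delta_d$ as $t\uparrow1$.

We claim that $\rho(t)>\Delta_d$. Otherwise the ball of volume $|\Omega_t|$ has radius at most $t$. Its $t\Lambda$-translates are disjoint, and its value of $J$ is at most $e$. By Theorem~\ref{thm:tangent}, $\Omega_t$ is this ball. But on the boundary of a ball of radius less than one, the normalized eigenfunction has $|\nabla u|^2>\alpha$ everywhere. This contradicts the vanishing of $p$ off the contacts. Hence $\rho(t)$ takes every value in some interval $(\Delta_d,\rho_d)$.

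Fix $t$ with $\rho(t)=\rho$. Dilate a competitor so that its volume per cell is $t^dv_\Lambda$. Then $\sum_i|\Omega_i|\le k|\Omega_t|$, and \eqref{eq:tangent} gives $\sum_i\lambda_1(\Omega_i)\ge k\lambda_1(\Omega_t)$. Equality falls under the last assertion of Theorem~\ref{thm:tangent}.

The domain $\Omega=t^{-1}\Omega_t$ has the stated regularity and symmetry by Proposition~\ref{prop:cell}. The contacts have positive measure because $f>0$. For $d=2,8$ the reflection in $\nu^\perp$ belongs to $G$. Thus $h_\nu=h_{-\nu}\le t$, and $\Omega$ lies in the Voronoi cell.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:container}]
For the upper bound, scale the optimal lattice packing to have volume per cell $(1-\eps)|U|/k$. For large $k$ at least $k$ of its cells lie in $U$. Keep $k$ of them and let $\eps\downarrow0$. All their eigenvalues are equal, so this bounds both limits.

For the lower bound it suffices to treat the mean. Dilate $U$ to a set $U_k$ of volume $kt^dv_\Lambda$, where $\rho(t)=\rho$. Take $\Gamma=Nt\Lambda$ with $N$ large. In the packing $\{\Omega_t+tv\}$, delete the cells that meet $U_k+\Gamma$ and insert the given cells. Since $|\partial U|=0$, the number deleted per period is $k'=k+o(k)$ as $k\to\infty$. Theorem~\ref{thm:tangent} gives
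\[
 \sum_{i=1}^kJ(\Omega_i)-kJ(\Omega_t)\ge\frac{\kappa tf}d(k-k')=-o(k).
\]
As $\sum_i|\Omega_i|\le k|\Omega_t|$, the mean eigenvalue is at least $\lambda_1(\Omega_t)-o(k)/k$. Undoing the dilation completes the proof.
\end{proof}

\section{Larger filling fractions}

The closeness of $\rho$ to $\Delta_d$ was used twice. It keeps every relevant cell in the region where Lemma~\ref{lem:convex} gives convexity. It also makes the elastic response of a cell, which is $o(f)$, smaller than the geometric stiffness in Proposition~\ref{prop:points}. Neither fact is available when the cells fill space. The disjointness estimate in Step~1 of Theorem~\ref{thm:tangent}, on the other hand, uses no information about the shapes of the cells.

\begin{question}
Let $d\in\{2,8,24\}$. Is the least energy attained by the $\Lambda$-translates of one cell for every $\Delta_d<\rho\le1$?
\end{question}

For $d=2$, the case $\rho=1$ with the regular hexagon as the cell is the conjecture of Caffarelli and Lin.

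\end{document}
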